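# Large isoperimetric regions and the renormalized volume of asymptotically hyperbolic manifolds in all dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $(M^n,g)$, $n\ge3$, be asymptotically hyperbolic with scalar curvature at least $-n(n-1)$ and timelike mass. We prove that every sufficiently large volume is enclosed by a unique isoperimetric hypersurface, and that these hypersurfaces foliate the end. Nothing is assumed about the mass aspect or the topology. We also prove that the renormalized volume and the volume-renormalized mass are nonnegative in every dimension. In dimension three, we remove the pinching, genus and Hawking mass conditions from the uniqueness theorem for stable constant mean curvature surfaces enclosing a large ball.

## 1. Introduction

Throughout, $n\ge 3$ and $k=n-1$. The metric of $\mathbb H^n$ is $\bar g=dr^2+\sinh^2r\,g_{S^k}$, and $\sigma$ is the standard measure on $S^k\subset\mathbb R^n$. Bars indicate hyperbolic quantities.

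Let $(M^n,g)$ be smooth, connected and complete, with compact, possibly empty, boundary. It is *asymptotically hyperbolic* if the complement of a compact set is identified with $\{r>r_0\}\subset\mathbb H^n$ so that $e^{nr}(g-\bar g)$ is uniformly bounded in $C^{2,\alpha}$ on unit balls. We call it *admissible* if, in addition,
$$\operatorname{scal}_g\ge -nk,\qquad H_{\partial M}\le k,$$
where the normal of $\partial M$ points into $M$.

Let $B_r$ be the compact region bounded by the coordinate sphere $S_r$, and let $\bar B_r\subset \mathbb H^n$ be the hyperbolic ball. The *renormalized volume* is
$$\mathcal V=\lim_{r\to\infty}\big(|B_r|_g-|\bar B_r|_{\bar g}\big).$$
The mass vector $(m_0,\vec m)$ is recalled in Section 2. It is *timelike* if $m_0>|\vec m|$. In that case, composing the chart with an isometry makes it *balanced*, meaning $\vec m=0$.

By the positive mass theorem, an orientable admissible manifold other than $\mathbb H^n$ has timelike mass in each of the following cases:

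- $M$ is spin, which includes $n=3$ [W, CH];
- $\partial M=\emptyset$ [CD, HJM, HKLZ].

We regard every region as containing a collar attached behind $\partial M$. Thus the perimeter $P(\Omega)$ counts the part of $\partial M$ that $\Omega$ does not cover, and $|\Omega|$ is the volume in $M$. The isoperimetric profile is $I(V)=\inf\{P(\Omega):|\Omega|=V\}$, and $\bar I$ is the profile of $\mathbb H^n$.

### Previous results

*Isoperimetry.* In dimension three, Chodosh [Ch] proved that large isoperimetric regions exist. Their uniqueness was proved for exact Schwarzschild–anti-de Sitter metrics [CGGK], for compact perturbations of these [Ch], and, by Chodosh, Eichmair, Shi and Zhu [CESZ], for metrics that agree with Schwarzschild–anti-de Sitter up to $O(e^{-5r})$. All these metrics are three-dimensional and have constant mass aspect. For asymptotically flat three-manifolds, uniqueness is known with general asymptotics [CESY].

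*Constant mean curvature.* Canonical CMC foliations in dimension three were constructed by Rigger, by Neves and Tian [NT], and by Nerz [Ne]. The uniqueness theorems for their leaves assume a priori control on the surface, such as pinching of its radii or a bound on its Hawking mass [NT, Ne, CESZ].

*Renormalized volume.* In dimension three, positivity is due to Brendle and Chodosh [BC, Ch]. It was extended in [DKM, KOP] and, in full generality, by McCormick [Mc]. For $n\ge4$, local and conformal results were known [DKM]. The general statement is a noncompact version of Schoen's volume conjecture, and it appears as a hypothesis in [Mc, Theorem D].

### New results

**Theorem A.** *Let $(M^n,g)$, $n\geq 3$, be admissible with timelike mass. For every sufficiently large $V$ there is exactly one isoperimetric region of volume $V$. It is bounded by $\partial M$ and a smooth sphere $\Sigma_V$. These spheres form a smooth foliation of a neighbourhood of infinity. In a balanced chart, $\Sigma_V$ is a graph $r=\rho_V+w_V(\theta)$ with $\|w_V\|_{C^1(S^k)}\to0$. Moreover,*
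$$I(V)=\bar I(V)-k\mathcal V+o(1).$$

**Theorem B.** *Every admissible $(M^n,g)$ satisfies $(n-1)\mathcal V+|\partial M|\ge0$. The inequality is strict if the mass is timelike. In particular, if $M$ is orientable and has no boundary, then $\mathcal V\geq 0$, with equality only for $\mathbb H^n$.*

**Corollary C.** *Let $n\ge3$.*

1. *Let $(M^n,g)$ be complete, without boundary, and asymptotic to $\mathbb H^n$ of order $\tau>\frac{n-1}2$ in the sense of [DKM, Mc]. If $\operatorname{scal}_g+n(n-1)$ is nonnegative and integrable, then the volume-renormalized mass is nonnegative.*
2. *Let $(\Omega^n,g)$ be compact, with $\operatorname{scal}_g\ge-n(n-1)$ and connected boundary of mean curvature $H>0$. Suppose that $\partial\Omega$ is isometric to the boundary of a strictly convex domain $\Omega_0\subset\mathbb H^n$, with mean curvature $H_0$. Then*
$$|\Omega|-\frac1{n-1}\int_{\partial\Omega}H\ \ge\ |\Omega_0|-\frac1{n-1}\int_{\partial\Omega_0}H_0 .$$

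**Theorem D.** *Let $(M^3,g)$ be admissible with timelike mass. There is $r_1$ such that every closed, connected, embedded, volume-preserving stable CMC surface enclosing $B_{r_1}$ is one of the $\Sigma_V$.*

The scalar curvature bound cannot be dropped from Theorem A [Ch, Section 10].

The proof has three parts. Section 3 shows that a renormalized action "area minus $k$ times volume", modelled on horospheres, is minimized only by $M$ itself. Section 4 proves a stability estimate for the hyperbolic isoperimetric inequality that does not degenerate at large volume. Section 5 combines the two to show that large isoperimetric regions exist and exhaust $M$. The third part, Section 6, is a uniqueness theorem for almost umbilic CMC hypersurfaces.

For $n\le7$, Section 3 needs only Gauss–Bonnet and the classical positive mass theorem. For $n\geq8$ it uses the recent theorem of Brendle and Wang [BW].

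## 2. Preliminaries

### Almost minimizers

A set $\Omega$ is a *$\Lambda$-minimizer* if $P(\Omega;U)\le P(\Omega';U)+\Lambda|\Omega\triangle\Omega'|$ whenever $U$ is a unit ball and $\Omega\triangle\Omega'\Subset U$. Away from $\partial M$, such sets satisfy uniform density estimates, and their singular set has dimension at most $n-8$. We also use the small-excess regularity theorem in the following form; see [Ma, Part III].

**(R)** Let $Z$ be a unit vector field with bounded derivative on a unit ball $U$ in the end. If $\int_{\partial^*\Omega\cap U}(1-\langle Z,\nu\rangle)$ is small, then $\partial\Omega$ is regular in the concentric ball of half the radius, with uniform $C^{1,\beta}$ bounds, and $|\nu-Z|$ is small there.

When the mean curvature is prescribed, Schauder theory gives higher estimates.

### The positive mass theorem of Brendle and Wang

We use this special case of [BW, Theorem 1.5].

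**Theorem 2.1.** *Let $(N^k,\gamma)$, $k\ge3$, be complete and connected, with an end isometric to the exterior of a Euclidean ball. If $k=3$, assume that this is the only end. Let $\varrho,Q$ be positive smooth functions with $\varrho=1$ and $Q=c|x|^{-k-1/2}$ on that end. Then the inequality*
$$\int\varrho|\nabla\psi|^2+\frac12\int\varrho\Big(\operatorname{scal}_\gamma-2\Delta\log\varrho-\frac{k+1}{k+2}|\nabla\log\varrho|^2\Big)\psi^2\ge\int\varrho Q\psi^2\tag{2.1}$$
*fails for some smooth $\psi$ that is constant far out in that end and has bounded support elsewhere.*

When $\varrho=1$, $k\le 7$ and there is one end, this follows from the classical positive mass theorem. Indeed, (2.1) would give a conformal scalar-flat metric of negative mass [Sc].

### The mass aspect

Put $h=g-\bar g$, and define $\mu(r,\theta)=\sinh^nr\,(\bar H-H)$, where the mean curvatures are those of $S_r$. Both $\mu$ and $\partial_r\mu$ are bounded and uniformly Hölder continuous in $r$.

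For any hypersurface, $\bar H-H$ is a smooth function of $h$, $\bar\nabla h$, the normal $\bar\nu$ and the second fundamental form $\bar A$. It vanishes when $h=\bar\nabla h=0$. Hence, when $\bar A$ is bounded,
$$\sinh^nr\,(\bar H-H)=\mu+O\big(|\bar\nu-\partial_r|+|\bar A-\coth r\,\bar g|\big).\tag{2.2}$$

**Lemma 2.2.** *If $M$ is admissible, then $\mu(r,\cdot)\to\mu_\infty$ and $\partial_r\mu(r,\cdot)\to0$ weakly-$*$ in $L^\infty(S^k)$, for some $\mu_\infty$. Up to a positive constant, the mass vector of [CH] is*
$$(m_0,\vec m)=\int_{S^k}(1,\theta)\,\mu_\infty\,d\sigma .$$
*If $\rho_j\to\infty$, and $r_j:S^k\to(r_0,\infty)$ are such that $r_j-\rho_j$ has a finite limit almost everywhere, then $\mu(r_j(\theta),\theta)\to\mu_\infty$ weakly-$*$.*

*Proof.* The mass one-form
$$\mathbb U=\cosh r\,(\operatorname{div}h-d\operatorname{tr}h)-h(\nabla\cosh r,\cdot)+\operatorname{tr}h\;d\cosh r$$
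satisfies $\operatorname{div}\mathbb U=\cosh r\,(\operatorname{scal}_g+nk)+O(e^{(1-2n)r})$. Its flux through $S_r$ is bounded, so the sign of $\operatorname{scal}_g+nk$ gives $\operatorname{div}\mathbb U\in L^1$. For $\eta\in C^\infty(S^k)$ we have $\langle\nabla\eta,\mathbb U\rangle=O(e^{-nr})\in L^1$. Thus the flux of $\eta\mathbb U$ converges.

The linearization of mean curvature is
$$2(\bar H-H)=(\operatorname{div}h-d\operatorname{tr}h)(\partial_r)+\coth r\operatorname{tr}_{S_r}h+\operatorname{div}_{S_r}h(\partial_r,\cdot)^\top+O(e^{-2nr}).$$
After an integration by parts, it shows that the flux of $\eta\mathbb U$ is $2\int\mu\eta\,d\sigma+O(e^{-r})$. This proves the convergence of $\mu$, and the choices $\eta=1,\theta_i$ give the mass integrals.

A convergent function with uniformly continuous derivative has derivative tending to zero. This gives the claim for $\partial_r\mu$. For the last claim, approximate the limit of $r_j-\rho_j$ by simple functions and use the bound on $\partial_r\mu$. ∎

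## 3. The horospherical action

In this section $M$ is admissible. We combine the brane action of [ACG] with Schoen and Yau's idea of minimizing over the asymptotic height [Sc].

Fix $\xi\in S^k$. Take half-space coordinates $(x,z)\in\mathbb R^k\times(0,\infty)$ with
$$\bar g=\frac{dx^2+dz^2}{z^2},\qquad \frac1z=\cosh r-\sinh r\;\theta\cdot\xi,\qquad 2\cosh r=\frac{1+|x|^2+z^2}{z}.$$
Let $X$ be a smooth vector field with $|X|\le1$ that vanishes near $\partial M$ and equals $-\nabla z/|\nabla z|$ outside a compact set.

The level sets of $z$ are horospheres, so $k-\operatorname{div}X=O(e^{-nr})$, which is integrable. The flux of $X$ through $S_r$ is $k|\bar B_r|+O(e^{-r})$. Hence
$$\int_M(k-\operatorname{div}X)=k\mathcal V.\tag{3.1}$$

We also have, as $c\to0$ (compare [JM]),
$$\int_{\{z<c\}}(k-\operatorname{div}X)=c\,\big(m_0-\vec m\cdot\xi+o(1)\big).\tag{3.2}$$
To see this, substitute $r=\log(2/c)+s$. The domain lies in $\{s>-\log 2\}$ and converges to $\{e^{-s}<1-\theta\cdot\xi\}$. By (2.2) the integrand is $c\,e^{-s}(\mu+o(1))\,ds\,d\sigma$, and it is dominated by $Cce^{-s}$. Now apply Lemma 2.2.

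For any set $\Omega$ of locally finite perimeter, define
$$\mathcal E(\Omega)=\int_{\partial^*\Omega}(1-\langle X,\nu\rangle),\qquad \mathcal A(\Omega)=\mathcal E(\Omega)+\int_{M\setminus\Omega}(k-\operatorname{div}X).$$
Under compactly supported changes of $\Omega$, the action $\mathcal A$ changes exactly as $P(\Omega)-k|\Omega|$ does. Also $\mathcal A(M)=0$ and $\mathcal A(\emptyset)=|\partial M|+k\mathcal V$. So Theorem B is the case $\Omega=\emptyset$ of the following theorem.

**Theorem 3.1.** *$\mathcal A(\Omega)\ge0$ for every $\Omega$. If the mass is timelike, equality holds only for $\Omega=M$.*

Let $\phi>-k$ be smooth and equal to $\varepsilon e^{-(n-1/2)r}$ near infinity, with $\varepsilon\ge0$. Put
$$\mathcal A_\phi(\Omega)=\mathcal A(\Omega)+\int_{M\setminus\Omega}\phi .$$
By the divergence theorem, $\mathcal E$ is lower semicontinuous and controls the perimeter locally. The bulk terms are bounded and continuous under $L^1_{\rm loc}$ convergence. Therefore $\mathcal A_\phi$ has a minimizer among all sets. Any minimizer is a $\Lambda$-minimizer, and its boundary $\Sigma$ satisfies $H=k+\phi$ at interior regular points.

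**Lemma 3.2.** *A minimizer $\Omega$ of $\mathcal A_\phi$ satisfies one of the following.*

1. *$\Omega=M$.*
2. *$\Omega$ is bounded.*
3. *Outside a compact set, $\Omega=\{z>\zeta(x)\}$, where $\zeta:\mathbb R^k\to(0,\infty)$ is smooth, $\nabla\zeta\to0$ at infinity, and $\int\zeta^{-k}|\nabla\zeta|^2dx<\infty$.*

*Proof.* Since $\mathcal E(\Omega)<\infty$, (R) shows that $\Sigma$ is smooth with bounded curvature outside a compact set, and that $\nu-X\to0$ at infinity.

For $L$ large, consider the three regions $\{z<1/L\}$, $\{z>L\}$ and $\{|x|>L\}$. In each of them $\Sigma$ has Euclidean slope at most one, with $\Omega$ above it. So in these regions $\Omega=\{z>\zeta_i(x)\}$, where
$$\zeta_1\in[0,1/L],\qquad \zeta_2\in[L,\infty],\qquad \zeta_3\in[0,\infty].$$
Each $\zeta_i$ is locally $1$-Lipschitz or identically $\infty$. On these graphs, the integrand of $\mathcal E$ is comparable to $\zeta_i^{-k}|\nabla\zeta_i|^2dx$.

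If $\zeta_i$ has a zero, then it vanishes identically. Otherwise there is a ball on which $\zeta_i>0$, with a zero $x_0$ on its boundary. Apply the Sobolev inequality to $\zeta_i^{1-k/2}$ if $k\ge3$, and Trudinger's inequality to $\log\zeta_i$ if $k=2$. Either way $\zeta_i^{-k}$ is integrable on the ball. This contradicts $\zeta_i\le|x-x_0|$.

If $\zeta_3\equiv0$, then $\zeta_1\equiv0$ and $M\setminus\Omega$ is bounded. Filling it in would lower the action, so $\Omega=M$. If $\zeta_3\equiv\infty$, then $\zeta_1>0$ and $\zeta_2\equiv\infty$, so $\Omega$ is bounded. Otherwise all the $\zeta_i$ are positive and finite, which gives the third case. ∎

**Proposition 3.3.** *Let $\varepsilon>0$, and let $\Omega$ minimize $\mathcal A_\phi$. If $Q:=n\phi-|\nabla\phi|$ is positive on $\Sigma\cup\partial M$, then $\Omega=M$.*

*Proof.* Near $\partial M$, the parallel hypersurfaces have mean curvature less than $k+\phi$. The usual barrier argument shows that $\Omega$ contains a neighbourhood of $\partial M$.

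If $\Omega$ were bounded, adding the horoball $\{z>L\}$ with $L$ large would change the action by $-\int_{\{z>L\}}(k-\operatorname{div}X+\phi)<0$. It remains to exclude the third case of Lemma 3.2.

Let $S$ be the singular set of $\Sigma$, which is compact. Let $(N,\gamma)$ be the component of $\Sigma\setminus S$ that contains the end. The second variation, the Gauss equation, and the inequalities $|A|^2\ge H^2/k$ and $\operatorname{scal}_g\ge-nk$ give
$$\mathcal J(\psi):=\int_N|\nabla\psi|^2+\tfrac12\operatorname{scal}_\gamma\psi^2\ \ge\ \int_NQ\psi^2\tag{3.3}$$
for $\psi\in C_c^\infty(N)$.

**The case $k=2$.** Here $S=\emptyset$, and the end is quasiconformal to the exterior of a disc. So there are cutoffs $\psi_i\uparrow1$ with $\int|\nabla\psi_i|^2\to0$.

On the end, let $e_1$ be the normalized tangential projection of $z\partial_{x_1}$. The hyperbolic covariant derivatives of $z\partial_{x_1}$ are vertical, and $A$ is bounded. Hence
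$$|\nabla^Ne_1|\le C(|\nu-X|+e^{-3r})\in L^2(N).$$
By Gauss–Bonnet and Stokes' theorem, $\frac12\int\operatorname{scal}_\gamma\psi_i^2=2\pi(\chi(N)-1)+O(\|\nabla\psi_i\|_2)$. Since $\chi(N)\le1$, this contradicts (3.3).

From now on $k\ge3$.

**Step 1: asymptotics.** By the Sobolev inequality, $v=\zeta^{1-k/2}-c$ lies in $L^{2k/(k-2)}$ for some $c\ge0$. Since $\zeta\le C(1+|x|)$, we have $\int\zeta^{-k}=\infty$, and so $c>0$. As $\zeta$ is Lipschitz, it follows that $\zeta\to z_\infty\in(0,\infty)$.

On the end, $e^{-r}$ is comparable to $|x|^{-2}$. With $W=\sqrt{1+|\nabla\zeta|^2}$, the equation $H=k+\phi$ becomes
$$\zeta\operatorname{div}(\nabla\zeta/W)+k/W=k+O(|x|^{-2k}).$$
In terms of $v$,
$$\Delta v=O\big(|\nabla v|^2|\nabla^2v|+|\nabla v|^4+|x|^{-2k}\big).\tag{3.4}$$
Schauder estimates bound the first three derivatives of $v$ at $x$ by $C(\operatorname{osc}_{B_1(x)}v+|x|^{-2k})$.

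In particular $|\Delta v|\le C|\nabla v|^2+C|x|^{-2k}$. So $\Delta e^{\pm Cv}\ge-C'|x|^{-2k}$, and comparison with a multiple of $|x|^{2-k}-|x|^{1-k}$ gives $v=O(|x|^{2-k})$.

Now (3.4) gives $\Delta v=O(|x|^{-k})$, so $\nabla v=O(|x|^{1-k})$ by the scaled gradient estimate. The Schauder estimate gives the same bound for $\nabla^2v$ and $\nabla^3v$. Then $\Delta v$ and its gradient are $O(|x|^{-2k})$. Consequently
$$v=a|x|^{2-k}+O_2(|x|^{1-k}),$$
where $O_2$ includes the corresponding scaled bounds on two derivatives.

**Step 2: varying the height.** Deform $\Sigma$ by a vector field $Y$ that vanishes near $S\cup\partial M$ and equals $-z_\infty\partial_z$ for large $|x|$. The derivative of $\mathcal A_\phi$ along the deformation is
$$\int_{\Sigma_s}(H-k-\phi)\langle Y,\nu\rangle$$
plus a boundary term at infinity. The integrand of $\mathcal E$ is $\zeta^{-k}(W-1)+O(e^{-nr}|\nabla\zeta|^2)$. So the boundary term is a nonzero multiple of $\lim_{L\to\infty}\int_{|x|=L}\partial_{|x|}\zeta$, and hence of $a$. Since $\Omega$ minimizes among all sets, $a=0$.

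The boundary term therefore vanishes for all small $s$, and
$$\gamma=z_\infty^{-2}dx^2+O_2(|x|^{1-k}),\qquad \langle Y,\nu\rangle=1+O_2(|x|^{1-k}).$$
Differentiating once more and integrating by parts gives (3.3) for $\psi=\langle Y,\nu\rangle$. By approximation, (3.3) holds for every smooth $\psi$ that vanishes near $S$ and is constant near infinity.

**Step 3: flattening the end.** If $f$ vanishes for $|x|\le L$, where $L$ is large, then integration along rays gives $\int|x|^{-k-1/2}f^2\le C\int|\nabla f|^2$ with $C$ independent of $L$. Since $\operatorname{scal}_\gamma=O(|x|^{-k-1})$, we may fix $L$ so that $\mathcal J(f)\ge\frac12\int|\nabla f|^2$ for such $f$.

Choose $\chi_1^2+\chi_2^2=1$, with $\chi_2$ supported in $\{|x|>L\}$ and equal to one on $\{|x|>2L\}$. Then
$$\mathcal J(\chi_1\psi)+\mathcal J(\chi_2\psi)=\mathcal J(\psi)+\int(|\nabla\chi_1|^2+|\nabla\chi_2|^2)\psi^2\le C\mathcal J(\psi),$$
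because $Q>0$. As $\mathcal J(\chi_1\psi)\ge0$, we obtain
$$\int_{\{|x|>2L\}}|\nabla\psi|^2+|x|^{-k-1/2}\psi^2\le C\mathcal J(\psi).$$

Now interpolate between $\gamma$ and the flat metric on $\{L'<|x|<2L'\}$, with $L'\gg L$. This changes $\mathcal J(\psi)$ by at most $CL'^{-1/2}\mathcal J(\psi)$. We may therefore assume that the end is exactly Euclidean, and that (3.3) holds with a smooth positive $Q$ equal to $c|x|^{-k-1/2}$ near infinity. If $S=\emptyset$, this contradicts Theorem 2.1 with $\varrho=1$.

**Step 4: the singular set.** We use a conformal blow-up in the manner of [BHHSZ, BW]. Here $k\ge7$ and $\mathcal H^{k-5}(S)=0$. For each $l\ge1$, cover $S$ by finitely many ambient balls $B(p_{li},s_{li})$ with $p_{li}\in S$ and $\sum_is_{li}^{k-5}\le2^{-l}$. Let $d_{li}$ be the ambient distance to $p_{li}$, and let $\chi$ be a fixed cutoff with small support, equal to one near zero. Put
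$$\Psi=\sum_{l,i}s_{li}^{k-5}\,\chi(d_{li})\,d_{li}^{3-k}.$$
This function is smooth on $N$.

Since $H$ is bounded, $\frac12\Delta_Nd^2\ge k-Cd$ for each $d=d_{li}$. With $|\nabla d|\le1$, this gives $\Delta_N(\chi(d)d^{3-k})\le C-cd^{1-k}$. Therefore $\Delta\Psi\le C-cs_{li}^{-4}$ on $B(p_{li},s_{li})$. Taking $l$ large, we see that $\Delta\Psi\le0$ outside a compact subset of $N$.

Set
$$w=1+\delta\Psi,\qquad \tilde\gamma=w^{\frac{k+2}{k-2}}\gamma,\qquad \varrho=w^{-\frac{k+2}2}.$$
We have $\Psi\ge cs_{li}^{-2}$ on $B(p_{li},2s_{li})$ for large $l$. A curve tending to $S$ crosses one of the annuli $B(p_{li},2s_{li})\setminus B(p_{li},s_{li})$ for every large $l$, and each crossing has $\tilde\gamma$-length at least $c\sqrt\delta$. So $\tilde\gamma$ is complete.

By the conformal change formulas, the left side of (2.1) for $(\tilde\gamma,\varrho)$ equals
$$\mathcal J(\psi)-\frac{k+2}{2(k-2)}\int_N\frac{\Delta w}{w}\psi^2.$$
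For small $\delta$ this is at least $\frac12\int_NQ\psi^2$. This contradicts Theorem 2.1. ∎

*Proof of Theorem 3.1.* Choose a smooth $\phi_0>0$ that equals $e^{-(n-1/2)r}$ near infinity and satisfies $|\nabla\phi_0|<n\phi_0$ everywhere. By Proposition 3.3, $M$ minimizes $\mathcal A_{\varepsilon\phi_0}$. Thus $\mathcal A_{\varepsilon\phi_0}\ge0$, and letting $\varepsilon\to0$ gives $\mathcal A\ge0$.

Now suppose that the mass is timelike, $\mathcal A(\Omega)=0$, and $\Omega\ne M$. We first produce minimizers through distant points, adapting an idea from [CCE].

Let $U_j$ be the closed unit ball about $(x,z)=(0,1/j)$. By Lemma 3.2 it is disjoint from $\Omega$ for large $j$. Choose $\chi\ge0$ supported in $U_j$ with $\int\chi>\int\phi_0$, and put $\phi=\varepsilon(\phi_0-\chi)$. Then $\mathcal A_\phi(\Omega)<0$, so $M$ does not minimize $\mathcal A_\phi$. By Proposition 3.3, the boundary of any minimizer meets $U_j$. Letting $\varepsilon\to0$, we obtain $\Omega_j$ with
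$$\mathcal A(\Omega_j)=0,\qquad \partial\Omega_j\cap U_j\ne\emptyset .$$

Pass to a local limit $\Omega_\infty$. Then $\mathcal A(\Omega_\infty)=0$, so $\mathcal E(\Omega_j)\to\mathcal E(\Omega_\infty)$. By lower semicontinuity on compact sets, the part of $\mathcal E(\Omega_j)$ outside a large compact set is uniformly small. So the functions $\zeta_1$ from the proof of Lemma 3.2 are defined with the same $L$ for all large $j$. They are $1$-Lipschitz, and their values at $x=0$ tend to zero. Lemma 3.2 now forces $\Omega_\infty=M$, and hence $\mathcal E(\Omega_j)\to0$.

By the density estimates, $\Omega_j$ eventually contains a neighbourhood of any given $S_R$. By minimality it then contains $B_R$. Together with (R), this gives
$$M\setminus\Omega_j=\{z\le\zeta_j(x)\},\qquad 0<\zeta_j\le o(1)\langle x\rangle,$$
where $\langle x\rangle=(1+|x|^2)^{1/2}$ and $\|\nabla\zeta_j\|_\infty\to0$.

Put $\lambda_j=\int\zeta_j\langle x\rangle^{-2n}dx$, which tends to zero. We have
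$$|k-\operatorname{div}X|\,d\mathrm{vol}\le C\langle x\rangle^{-2n}dx\,dz .$$
So $\mathcal A(\Omega_j)=0$ implies $\int\zeta_j^{-k}|\nabla\zeta_j|^2\le C\lambda_j$.

Let $c_j$ be the mean of $\zeta_j$ on the unit ball. The Poincaré inequality on that ball, integration along rays, and Cauchy–Schwarz give
$$\int|\zeta_j-c_j|\langle x\rangle^{-2n}\le C\int|\nabla\zeta_j|\langle x\rangle^{1-2n}\le C\lambda_j^{1/2}\Big(\int\zeta_j^k\langle x\rangle^{2-4n}\Big)^{1/2}=o(\lambda_j).$$
Thus $c_j$ is comparable to $\lambda_j$. By (3.2),
$$0=\mathcal A(\Omega_j)\ge\int_{\{z<c_j\}}(k-\operatorname{div}X)-o(c_j)=c_j\big(m_0-\vec m\cdot\xi+o(1)\big)>0 .$$
This is a contradiction. ∎

## 4. Stability of large hyperbolic balls

All quantities in this section are hyperbolic. Let $E\subset\mathbb H^n$ be bounded, with finite perimeter and positive volume. Its *deficit* is $D(E)=P(E)-\bar I(|E|)\ge0$. Its *centre* $p$ is the unique minimizer of $q\mapsto\int_Ed(q,\cdot)$. In polar coordinates about $p$ we have $\int_E\theta=0$. Define the measure
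$$\omega=(1-\nu_r)\,\mathcal H^k\llcorner\partial^*E,\qquad \nu_r=\langle\nu,\partial_r\rangle .$$

Estimates for such quantities in terms of the deficit go back to [FJ, BDS]. We need one that is uniform as the volume tends to infinity.

**Theorem 4.1.** *Suppose that $|E_j|\to\infty$ and that $D(E_j)$ is bounded. Let $U_j$ be empty, or balls of a fixed radius with $d(p_j,U_j)\to\infty$. Then*
$$D(E_j)\ge\omega_j(U_j)+\tfrac12\,\omega_j(\mathbb H^n\setminus U_j)-o(1).\tag{4.1}$$
*Moreover, for each fixed $R$,*
$$|B_R(p_j)\setminus E_j|\le\omega_j(\mathbb H^n)+o(1).\tag{4.2}$$

*Proof.* We drop the index $j$ and pass to subsequences freely. Let $|B_\rho(p)|=|E|$ and $s=\sinh\rho$. Since $\operatorname{div}\partial_r=k\coth r$,
$$\omega(\mathbb H^n)=D+\Gamma,\qquad \Gamma:=\int(\mathbf 1_E-\mathbf 1_{B_\rho})\,k(\coth\rho-\coth r)\ge0 .$$
So (4.1) is equivalent to
$$\Gamma\le\tfrac12\,\omega(\mathbb H^n\setminus U)+o(1).\tag{4.3}$$
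In Steps 1–5 we assume that $\Gamma$ is bounded, so that $\omega(\mathbb H^n)$ is bounded. Step 6 removes this assumption.

**Step 1: filling holes.** Let $E_\theta\subset(0,\infty)$ be the section of $E$ along the ray with direction $\theta$. Let $t(\theta)$ be its essential supremum, or zero if it is empty. Put $\hat E=\{r<t(\theta)\}$.

On almost every ray, each gap of $E_\theta$ below $t(\theta)$ ends at a point of $\partial^*E$ with $\nu_r<0$. At such a point $|\nu_r|\le\frac12(1-\nu_r)$. Bounding each gap by the whole segment below its endpoint, the area formula gives
$$|\hat E\setminus E|\le\omega(\mathbb H^n),\qquad \int_{\hat E\setminus E}k(\coth r-1)\le\frac12\int_{\{\nu_r<0\}}\eta(r)\,d\omega .\tag{4.4}$$
Here $\eta(b)=\sinh^{-k}b\int_0^bk(\coth r-1)\sinh^kr\,dr$ is at most one and tends to zero as $b\to\infty$.

Define $G\ge0$ by $G(\rho)=0$ and
$$G'(r)=k(\coth\rho-\coth r)\sinh^kr=ks^{-1}\sinh^{k-1}r\,\sinh(r-\rho).$$
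Then
$$\Gamma=\int G(t)\,d\sigma+\int_{\hat E\setminus E}k(\coth r-\coth\rho).$$
In particular, $\int G(t)\,d\sigma$ is bounded. Put $\mathcal G=\{\nu_r\ge0\}\setminus U$. By (4.4), to prove (4.3) it suffices to show
$$\int G(t)\,d\sigma\le\tfrac12\,\omega(\mathcal G)+o(1).\tag{4.5}$$

**Step 2: a gradient estimate.** For $1\le a<b\le\infty$, let $u(\theta)=|E_\theta\cap(a,b)|$ and $\mathcal S=\partial^*E\cap\{a<r<b\}$. For a vector field $Z$ on $S^k$,
$$\Big|\int u\operatorname{div}Z\,d\sigma\Big|\le\int_{\mathcal S}\sinh^{1-k}r\;|Z|\sqrt{2(1-\nu_r)},\tag{4.6}$$
$$\int_{\mathcal S}\sinh^{-k}r\;|Z|^2\le\int_{\{t>a\}}|Z|^2d\sigma+\sinh^{-k}a\;\|Z\|_\infty^2\,\omega(\mathcal S).\tag{4.7}$$
The first inequality is the divergence theorem. For the second, write $1=\nu_r+(1-\nu_r)$, and note that on each ray the number of exits exceeds the number of entries by at most one.

The set $\partial^*E\setminus\mathcal G$ has bounded area. Applying Cauchy–Schwarz on $\mathcal G$, we get
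$$\Big|\int u\operatorname{div}Z\Big|\le\sinh^{1-k/2}a\,\sqrt{2\omega(\mathcal G)}\,\|Z\|_2+Ce^{(1-k)a}\|Z\|_\infty .$$
By Hahn–Banach, $Du$ is the sum of an $L^2$ field and a measure with these respective bounds. The operator $\Delta^{-1}\operatorname{div}$ is a contraction from $L^2$ to $\dot H^1$, and it is bounded from measures to $L^1$. By (4.4), $a+u$ differs from the truncation of $t$ to $[a,b]$ by $O(e^{-ka})$ in $L^1$. Therefore
$$\begin{gathered}\min(\max(t,a),b)-\rho=u_1+u_2,\\ \|\nabla u_1\|_2^2\le2\,\omega(\mathcal G)\sinh^{2-k}a,\qquad \|u_2\|_1\le Ce^{(1-k)a}.\end{gathered}\tag{4.8}$$

**Step 3: the outer tail.** Suppose that $a\ge1$ and $\sigma(t>a)\le\frac12\sigma(S^k)$. We claim that, for all integers $l\ge0$,
$$|\hat E\setminus B_{a+l}|\le C2^{-l}e^{ka}\sigma(t>a)+C.\tag{4.9}$$

Put $A_i=e^{k(a+i)}\sigma(t>a+i)$. In the shell $\{a+i<r<a+i+1\}$, let $\omega_i$ be the mass of $\omega$, let $h_i$ be the volume of $\hat E\setminus E$, and let $u$ be as in Step 2. By (4.6) and (4.7),
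$$|Du|(S^k)\le Ce^{(1-k)(a+i)}\big(\omega_i(A_i+\omega_i)\big)^{1/2}.$$
The function $u$ vanishes on at least half the sphere. On $\{t>a+i+1\}$ it is at least $\frac12$, except on a set of measure at most $Ce^{-k(a+i)}h_i$. The Sobolev inequality for $BV$ functions and Young's inequality give
$$A_{i+1}\le Ch_i+C\big(\omega_i(A_i+\omega_i)\big)^{\frac k{2k-2}}\le C(h_i+\omega_i)+C\omega_i^{2/k}A_i .$$
The sums of the $h_i$ and of the $\omega_i$ are bounded. By the arithmetic–geometric mean inequality, any product of $l$ consecutive factors $C\omega_i^{2/k}$ is at most $C'2^{-l}$. Hence $\sum_{i\ge l}A_i\le C2^{-l}A_0+C$, which proves (4.9).

Now put $w=t-\rho$. The volume and centre conditions, together with (4.4), give
$$\int\Theta\int_\rho^{\rho+w}\sinh^kr\,dr\,d\sigma=O(1)\qquad\text{for }\Theta=1,\theta_1,\dots,\theta_n.\tag{4.10}$$

**Step 4: the case $k\ge3$.** Fix a small $\varepsilon>0$ depending only on $k$. Let $\tilde w$ be the truncation of $w$ to $[-\varepsilon,\varepsilon]$. For $|w|\le\varepsilon$,
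$$G(\rho+w)=(1+O(\varepsilon))\tfrac k2s^{k-2}w^2 .$$
Thus $\|\tilde w\|_2^2\le Cs^{2-k}$. By (4.8), $\tilde w=u_1+u_2$ with $\|u_1\|_{H^1}^2\le Cs^{2-k}$ and $\|u_2\|_1\le Cs^{1-k}$. The Sobolev and Chebyshev inequalities give
$$\sigma(|w|\ge\varepsilon)\le Cs^{1-k}.$$
By (4.9), it follows that $|\hat E\setminus B_{\rho+\varepsilon}|\le Cs$.

We have $G\le Cs^{k-2}$ on $[0,\rho+\varepsilon]$, and $G'\le Cs^{-2}\sinh^kr$ for $r>\rho$. So the set $\{|w|\ge\varepsilon\}$ contributes $O(1/s)$ to $\int G(t)$. Similarly, (4.10) gives $\int\Theta\tilde w=O(s^{2-k})=o(s^{1-k/2})$.

Let $v$ be the truncation of $u_1$ to $[-\varepsilon,\varepsilon]$. Then $\|\tilde w-v\|_2^2\le2\varepsilon\|u_2\|_1=o(s^{2-k})$. So the projection of $v$ onto the spherical harmonics of degrees zero and one is $o(s^{1-k/2})$. The next eigenvalue of $S^k$ is $2(k+1)$. Hence, by (4.8),
$$\int G(t)\,d\sigma\le(1+O(\varepsilon))\frac{k}{2(k+1)}\,\omega(\mathcal G)+o(1).$$
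For small $\varepsilon$, this proves (4.5).

**Step 5: the case $k=2$.** Now $c|w|-C\le G(\rho+w)\le C(|w|+e^{2w})$, and $G(\rho+w)\to\frac12(e^{2w}-1)-w$ locally uniformly. In particular, $\|w\|_1$ is bounded.

Apply (4.8) with $a=\rho/2$ and $b=\infty$. Then $u_1$ is bounded in $H^1$, and $\sigma(w\le-\rho/2)\le C\rho^{-2}$. Since $w\ge-\rho$, we get $\|w-u_1\|_1\to0$. So $w\to w_\infty$ in $L^1$, with
$$\int|\nabla w_\infty|^2\le2\liminf\omega(\mathcal G).$$
By (4.9) with $a=\rho+C$, we also have $e^{2w}\to e^{2w_\infty}$ in $L^1$. Then (4.10) gives
$$\int(e^{2w_\infty}-1)=0,\qquad \int\theta\, e^{2w_\infty}=0.$$
Under these two constraints, the Chang–Yang inequality, proved by Gui and Moradifam [GM], states that $-\int w_\infty\le\frac14\int|\nabla w_\infty|^2$. Since $\int G(t)\to-\int w_\infty$, this proves (4.5).

In both cases $\sigma(t<R)\to0$ for fixed $R$. So (4.2) follows from (4.4).

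**Step 6: $\Gamma$ is bounded.** We use a continuity argument due to Christ; compare [DEFFL]. For a half-space $\mathcal H$ with reflection $\iota$, the polarization of $E$ is
$$\big((E\cup\iota E)\cap\mathcal H\big)\cup\big((E\cap\iota E)\setminus\mathcal H\big).$$
Polarization preserves volume and does not increase perimeter. It depends continuously on $\mathcal H$ in $L^1$, and it does nothing if $E\subset\mathcal H$.

Suitable iterated polarizations, in half-spaces containing a fixed point, converge in $L^1$ to the ball about that point [BF]. Slide each of these half-spaces in from infinity. This gives an $L^1$-continuous path from $E$ to sets arbitrarily close to a ball. The sets on the path are uniformly bounded, have volume $|E|$, and have deficit at most $D(E)$. The centre and $\Gamma$ vary continuously along the path.

Let $K=1+\sup D(E_j)$. If $\Gamma(E_j)>K$ for infinitely many $j$, we obtain sets with $\Gamma=K$ and $D\le K-1$. For these sets (4.3) holds with $U=\emptyset$, and it gives $\Gamma\le D+o(1)$. This is a contradiction. ∎

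## 5. Existence and exhaustion

From now on $M$ is admissible with timelike mass. Comparison with coordinate balls gives
$$I(V)\le\bar I(V)-k\mathcal V+o(1),\tag{5.1}$$
since $\bar I'\to k$.

For large $V$ the profile is nondecreasing, because intersecting with a mean convex ball $B_r$ does not increase perimeter. It is also uniformly Lipschitz. To see this, flow a nearly optimal set for a short time $s$, of either sign, along a cutoff of $\partial_r$. The volume changes at rate at least $V/2$, while the perimeter changes by at most $C|s|V$.

Consequently, large isoperimetric regions are $\Lambda$-minimizers with a uniform $\Lambda$. In particular, each of them is bounded.

**Proposition 5.1.** *Let $\Omega_j$ be bounded sets with $V_j=|\Omega_j|\to\infty$ and $P(\Omega_j)\le I(V_j)+o(1)$. Put $E_j=(\Omega_j\setminus B_{r_0})\cup\bar B_{r_0}\subset\mathbb H^n$. Then $\Omega_j\to M$ locally, $D(E_j)\to0$, and*
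$$P(\Omega_j)=\bar I(V_j)-k\mathcal V+o(1).$$

*Proof.* Compare $\Omega_j$ with $\Omega_j\cup B_R$ and use the monotonicity of $I$. For almost every $R>r_0$,
$$P(\Omega_j;B_R)\le|S_R\setminus\Omega_j|+o(1)\le Ce^{kR}.\tag{5.2}$$
So outside $B_R$, the perimeters and volumes measured with $g$ and with $\bar g$ differ by $O(e^{-R})$. This gives
$$\begin{aligned}P(\Omega_j)-\bar I(V_j)={}&D(E_j)+\big[P(\Omega_j;B_R)-k|\Omega_j\cap B_R|\big]\\&-\big[\bar P(E_j;\bar B_R)-k|E_j\cap\bar B_R|_{\bar g}\big]+O(e^{-R})+o(1).\end{aligned}\tag{5.3}$$
By (5.1), $D(E_j)$ is bounded, so Theorem 4.1 applies. Pass to a subsequence with $\Omega_j\to\Omega$ locally.

Suppose first that the centres $p_j$ stay bounded. By (4.2), $M\setminus\Omega$ has finite volume. Then $|S_R\setminus\Omega|\to0$ along a sequence of radii, and (5.2) gives $P(\Omega)=0$. So $\Omega=M$.

Otherwise we may assume that $p_j\to\xi\in S^k$. In the coordinates of Section 3, $\bar\nabla d(p_j,\cdot)\to-z\partial_z$ locally smoothly. By (4.1) with $U_j=\bar B_R$ and the divergence theorem,
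$$D(E_j)\ge\bar P(E_j;\bar B_R)-k|E_j\cap\bar B_R|_{\bar g}+\int_{S_R\cap\Omega_j}\langle X,\nu\rangle-O(e^{-R})-o(1).$$
Insert this in (5.3) and apply the divergence theorem in $M$:
$$P(\Omega_j)-\bar I(V_j)\ge\int_{\partial^*\Omega_j\cap B_R}(1-\langle X,\nu\rangle)-\int_{\Omega_j\cap B_R}(k-\operatorname{div}X)-O(e^{-R})-o(1).$$
Let $j\to\infty$ and then $R\to\infty$. By (3.1) and (5.1), we get $-k\mathcal V\ge\mathcal A(\Omega)-k\mathcal V$. Theorem 3.1 now gives $\Omega=M$.

Since $\Omega=M$, (5.2) gives $P(\Omega_j;B_R)\to0$. The trace inequality then gives $\bar P(E_j;\bar B_R)\to0$. So (5.3) becomes
$$P(\Omega_j)-\bar I(V_j)=D(E_j)-k\mathcal V+o(1).$$
Comparison with (5.1) proves the remaining claims. ∎

In particular, equality holds in (5.1).

**Proposition 5.2.** *Isoperimetric regions exist for all large volumes.*

*Proof.* Let $\Omega$ be a local limit of a minimizing sequence for the volume $V$. Put $V'=|\Omega|$ and $V''=V-V'$. Cut the sequence along distant spheres that meet it in small area, and apply the hyperbolic isoperimetric inequality to the outer parts. This gives
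$$I(V)\ge P(\Omega)+\bar I(V'')\ge I(V')+\bar I(V'').\tag{5.4}$$

By Proposition 5.1 and a diagonal argument, $V'\to\infty$ as $V\to\infty$. The expansion of $I$ then gives
$$\bar I(V')+\bar I(V'')-\bar I(V'+V'')\le o(1).$$
By concavity of $\bar I$, the left side is nondecreasing in $V''$. For fixed $V''=v>0$, it tends to $\bar I(v)-kv>0$. Hence $V''\to0$.

Finally, (5.4) and the Lipschitz bound give $\bar I(V'')\le\Lambda V''$. For small $V''$ this forces $V''=0$. So $\Omega$ is isoperimetric with volume $V$. ∎

Call a hypersurface *$\delta$-round* if it is closed, connected and embedded, has constant mean curvature in $(M,g)$, encloses $B_{1/\delta}$, and satisfies $|\bar A-\bar g|\le\delta$.

**Proposition 5.3.** *For each $\delta>0$, the boundary of every sufficiently large isoperimetric region is $\delta$-round.*

*Proof.* Let $\Omega_j$ be isoperimetric with $|\Omega_j|\to\infty$. By Proposition 5.1 and the density estimates, $\Omega_j$ eventually contains a neighbourhood of any given $S_R$. For exact minimizers (5.2) holds without the error term, so $\Omega_j\supset B_R$.

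Theorem 4.1 gives $\omega_j(\mathbb H^n)\to0$. By (4.2) and the density estimates, $d(p_j,\partial\Omega_j)\to\infty$. By (R), $\partial\Omega_j$ is smooth, and $\nu-\bar\nabla d(p_j,\cdot)\to0$ uniformly.

Thus $\partial\Omega_j$ is a radial graph about $p_j$, and all its pointed limits are horospheres. Its mean curvature is constant and bounded by $\Lambda$, so the convergence is $C^2$. ∎

## 6. Uniqueness of round hypersurfaces

We work in a balanced chart.

**Theorem 6.1.** *For small $\delta$, the following hold.*

1. *Every $\delta$-round hypersurface is a graph $r=\rho+w(\theta)$, and $\|w\|_{C^1(S^k)}\to0$ uniformly as $\delta\to0$.*
2. *Two $\delta$-round hypersurfaces are equal or disjoint.*
3. *A nontrivial infinitesimal normal deformation that changes the mean curvature by a constant has no zero.*

*Proof.* Consider a sequence of $\delta$-round hypersurfaces $\Sigma$ with $\delta\to0$. We pass to subsequences freely. Geometric operators on $\Sigma$ are taken with respect to $\bar g$.

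**Step 1: the graph.** The hypersurface $\Sigma$ bounds a convex body containing the origin. So it is a radial graph, with $\nu_r=\langle\bar\nu,\partial_r\rangle>0$. At a minimum of $\nu_r$,
$$0=\nabla_\Sigma\nu_r=(\bar A-\nu_r\coth r)\nabla_\Sigma r .$$
There, either $\nu_r=1$ or $\nu_r\coth r$ is a principal curvature. Hence $\nu_r\to1$ uniformly.

Define $y$ by $\sinh y=1/\sinh r$, so that $\bar g=\sinh^{-2}y\,(dy^2+g_{S^k})$. Regard $y$ as a function on $S^k$. Then $\lambda:=\max y\to0$ and $W:=\sqrt{1+|\nabla y|^2}=1/\nu_r\to1$.

Let $H$ be the constant $g$-mean curvature, and put $f=\bar H-H=O(y^n)$. Then
$$\sinh y\,\operatorname{div}(\nabla y/W)+k\cosh y/W=H+f.\tag{6.1}$$
Comparison with the circumscribed coordinate sphere gives $H>k$.

**Step 2: an almost subharmonic function.** This step is modelled on Obata's argument. Let $T=\cosh r$ and $N=\partial_{\bar\nu}T$. Since $\bar\nabla^2T=T\bar g$,
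$$\Delta_\Sigma T=kT-\bar HN,\qquad \Delta_\Sigma N=\langle\nabla_\Sigma\bar H,\nabla_\Sigma T\rangle+\bar HT-|\bar A|^2N .$$
Put
$$\Phi=HT-kN=\frac{H\cosh y-k/W}{\sinh y}.$$
Using $k|\bar A|^2\ge\bar H^2$ and $N>0$, we obtain
$$\Delta_\Sigma\Phi\ge(k-1)f\Delta_\Sigma T-k\operatorname{div}_\Sigma(f\nabla_\Sigma T).\tag{6.2}$$

Because $H>k$, we have $y^2+|\nabla y|^2\le Cy\Phi$. It follows that
$$y\le C\Phi,\qquad |\nabla_\Sigma T|^2\le C\Phi/y,\qquad |\Delta_\Sigma T|\le\Phi+|f|N\le C\Phi .$$
Test (6.2) with $(\Phi-t)_+$, where $t\ge0$. This gives
$$\int_{\Sigma\cap\{\Phi>t\}}|\nabla_\Sigma\Phi|^2\le C\int_{\Sigma\cap\{\Phi>t\}}y^n\Phi^2 .$$
The metric of $\Sigma$ is uniformly equivalent to $y^{-2}g_{S^k}$, and $y^{2-k}\ge1$. So on the round sphere, with $\Phi_*=\max\Phi$,
$$\int_{\{\Phi>t\}}|\nabla\Phi|^2d\sigma\le C\lambda\Phi_*^2\,\sigma(\Phi>t).\tag{6.3}$$

Let $t_0$ be a median of $\Phi$. For $t'>t\ge t_0$, the Sobolev inequality and (6.3) give
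$$(t'-t)\,\sigma(\Phi>t')^{1-1/k}\le C\sqrt\lambda\,\Phi_*\,\sigma(\Phi>t).$$
Stampacchia's iteration yields $\Phi_*\le t_0+C\sqrt\lambda\,\Phi_*$. With (6.3) for $t=0$ and the Poincaré inequality, this shows that $\Phi/\Phi_*\to1$ in $L^2$.

Equation (6.1) can be rewritten as
$$\operatorname{div}(\nabla y/W)+H\sinh y=\Phi\cosh y+f/\sinh y.\tag{6.4}$$
Integrating it gives $\Phi_*\le C\lambda$. The leading coefficients in (6.4) tend uniformly to those of the Laplacian. So $y/\lambda$ is bounded in $W^{2,p}(S^k)$, where we fix $p>k$. It converges in $C^1$ to some $u\ge0$ with $\max u=1$ and $\Delta u+ku$ constant. Thus
$$u=a+b\cdot\theta .$$

**Step 3: centring.** As in [NT], the mass enters through a balancing identity. For each hyperbolic Killing field $Y$, both $\int_\Sigma\langle Y,\bar\nu\rangle$ and $\int_\Sigma\bar H\langle Y,\bar\nu\rangle$ vanish. Take $Y=\theta_i\partial_r+\coth r\,\nabla^{S^k}\theta_i$. With $U=\sinh y$ and $F=f/U^n$, we get the $\mathbb R^n$-valued identity
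$$\int_{S^k}F\,(U\theta+\nabla U)\,d\sigma=0.\tag{6.5}$$

The function $u$ has at most one zero. So (2.2) and Lemma 2.2 show that $F\to\mu_\infty$ weakly-$*$. Divide (6.5) by $\lambda$ and use $u\theta+\nabla u=a\theta+b$. In the limit,
$$0=a\vec m+m_0b=m_0b.$$
Thus $b=0$, and $y/\lambda\to1$ in $C^1$. This proves the first claim.

We record two consequences. Dividing (6.1) by $\sinh y$ and integrating gives the first estimate below. The second follows from $\bar A-\bar g\to0$. Both hold uniformly on $S^k$:
$$H-k\cosh y/W=o(\lambda^2),\qquad \lambda\nabla^2y=o(1).\tag{6.6}$$

**Step 4: uniqueness.** Suppose that $y_0\ne y_1$ describe two such sequences whose members intersect. Then $y_0/\lambda$ and $y_1/\lambda$ both tend to $1$ in $C^1$, with the same $\lambda$. Put
$$d=y_1-y_0,\qquad \kappa=\|d\|_{W^{2,p}},\qquad \sinh\rho=1/\sinh\lambda .$$

The quantity $F$ has the form $\mathcal F(\theta,r,\nabla y,\sinh y\,\nabla^2y)$, with $\mathcal F(\theta,r,0,0)=\mu$. The first derivatives of $\mathcal F$ in its last three arguments are bounded, and uniformly continuous in those arguments. Since $r_1-r_0=-(1+o(1))\,d/\lambda$, (6.6) gives
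$$\lambda(F_1-F_0)=-\partial_r\mu(\rho,\cdot)\,d+o(\kappa)\quad\text{in }L^p.\tag{6.7}$$

Divide the two equations (6.1) by $\sinh y_i$ and subtract. By (6.6) and (6.7),
$$\Delta d+kd=\frac{H_1-H_0}{\sinh y_1}+o(\kappa)\quad\text{in }L^p .$$
So $(H_1-H_0)/\lambda=O(\kappa)$, and the right side is a constant plus $o(\kappa)$. By elliptic estimates, $d/\kappa$ converges strongly in $W^{2,p}$ to a nonzero function $a'+b'\cdot\theta$.

Now subtract the two identities (6.5) and divide by $\kappa$:
$$\int F_1\,\frac{(U_1-U_0)\theta+\nabla(U_1-U_0)}{\kappa}+\int\frac{\lambda(F_1-F_0)}\kappa\cdot\frac{U_0\theta+\nabla U_0}\lambda=0 .$$
The first integral tends to $m_0b'$. The second tends to zero, by (6.7) and the weak convergence $\partial_r\mu\to0$. Thus $b'=0$, and $d/\kappa$ converges uniformly to a nonzero constant. This is impossible, because $d$ has a zero. The second claim follows.

For the third claim, note that on an arbitrary graph the left side of (6.5) has components $-\int_\Sigma(H-c)\langle Y,\bar\nu\rangle$, for any constant $c$. So an infinitesimal deformation that changes $H$ by a constant satisfies the linearizations of both (6.1) and (6.5). The argument of Step 4 applies with derivatives in place of differences. ∎

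## 7. Proofs of the main results

Theorem B was proved in Section 3.

*Proof of Theorem A.* Existence and the expansion of $I$ were proved in Section 5. By Proposition 5.3, the boundaries of large isoperimetric regions are $\delta$-round. Disjoint radial graphs enclose different volumes, so Theorem 6.1 gives uniqueness and the asymptotic description.

Consider the map that sends a graph to its enclosed volume and its mean curvature modulo constants. Its linearization at $\Sigma_V$ has index zero, and it is injective by Theorem 6.1(3). The implicit function theorem gives a smooth family of CMC graphs through $\Sigma_V$, parametrized by volume. Their normal speed has no zero, again by Theorem 6.1(3). By Theorem 6.1(2), they are the isoperimetric boundaries for nearby volumes. Since the regions exhaust $M$, their boundaries foliate a neighbourhood of infinity. ∎

*Proof of Theorem D.* Let $\Sigma_j$ be surfaces as in the theorem, enclosing $B_j$. Comparison with the inscribed and circumscribed coordinate spheres gives $H_j\to2$.

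We use da Silveira's theorem [dS] on complete, noncompact, two-sided, volume-preserving stable CMC immersions. In $\mathbb R^3$ such a surface is a plane. In $\mathbb H^3$, if $H=2$, it is a horosphere.

The first statement and a blow-up at a point of maximal curvature show that the second fundamental forms of the $\Sigma_j$ are uniformly bounded. Every pointed limit is then a complete stable immersion in $\mathbb H^3$ with $H=2$. It is noncompact by the maximum principle, so it is a horosphere. Hence $\Sigma_j$ is $\delta$-round for large $j$. It meets a leaf $\Sigma_V$, and Theorem 6.1 shows that it equals that leaf. ∎

*Proof of Corollary C.* The volume-renormalized mass is
$$\mathfrak m_{VR}=\lim_{r\to\infty}\Big(\int_{S_r}(\operatorname{div}h-d\operatorname{tr}h)(\partial_r)+2k\big(|B_r|_g-|\bar B_r|_{\bar g}\big)\Big).$$
For the metrics of Theorem B it equals $2k\mathcal V$. We reduce to that case by the density argument that [DKM] use in dimension three. It relies on two results that they prove in every dimension:

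- Under our hypotheses, passing to the conformal metric with $\operatorname{scal}=-nk$ does not increase $\mathfrak m_{VR}$.
- On metrics with $\operatorname{scal}=-nk$, the mass $\mathfrak m_{VR}$ is continuous in the weighted space $C^{2,\alpha}_\beta$ for $\beta>k/2$.

So assume that $\operatorname{scal}_g=-nk$, and fix $k/2<\beta<\min(\tau,k)$. Cutting off $h$ gives metrics $g_j\to g$ in $C^{2,\alpha}_\beta$ that equal $\bar g$ outside compact sets. The operator $-\Delta+n$ is invertible on the spaces with weight $\beta$. So the implicit function theorem gives $v_j\to0$ in $C^{2,\alpha}_\beta$ such that $g_j'=(1+v_j)^{4/(n-2)}g_j$ has scalar curvature $-nk$.

Near infinity, $(-\bar\Delta+n)v_j=O(v_j^2)$. Use first the barriers $e^{-\beta'r}$ with $\beta'<n$, and then the barrier $e^{-nr}-e^{-(n+1)r}$. With Schauder estimates, this gives $v_j=O(e^{-nr})$ in $C^{2,\alpha}$. Thus $g_j'$ is admissible, and Theorem B gives
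$$\mathfrak m_{VR}(g)=\lim_{j\to\infty}\mathfrak m_{VR}(g'_j)\ge0 .$$

This proves the first statement. McCormick [Mc, Theorem D] proved that the first statement in dimension $n$ implies the second. ∎
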